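# Menger's problem for arbitrary subsets of Euclidean space in codimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $m$-dimensional subset of $\mathbb R^n$ with $m\le n-3$ has an $m$-dimensional compactification in $\mathbb R^n$. Such a set therefore embeds in the Menger compactum $\mu^n_m$, and we show that it also embeds in the Nöbeling space $\nu^n_m$. This solves Menger's problem of 1929 in every codimension except two. In codimension two, one extra ambient dimension suffices.

## 1. Introduction

Let $\nu^n_m$ be the set of points of $\mathbb R^n$ with at most $m$ rational coordinates, and let $\mu^n_m\subset\mathbb R^n$ be the $m$-dimensional Menger compactum. In the stable range $n\ge 2m+1$, the space $\nu^n_m$ was characterized by Nagórko [N1], Levin [Le] and Ageev [A]. For $n\le 2m$, even its universality has been open.

**Problem.** Let $X\subset\mathbb R^n$ have covering dimension $m$. Does $X$ have an $m$-dimensional compactification that embeds in $\mathbb R^n$? Does $X$ embed in $\nu^n_m$?

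The first question asks whether dimension satisfies the compactification axiom in Menger's axiomatics [M]. A positive answer to the second is conjectured in [C], and is described in [N2] as the main part of the conjectured characterization of unstable Nöbeling spaces. See [En, HW, N2] for the history.

To my knowledge, the best previous results are the following positive answers:

* for $n\ge 2m+1$, by the classical embedding theorem [HW, Ch. V];
* for $m\ge n-1$, also classical [En];
* for compact $X$, by Štan'ko [S], who proved that every compact subset of $\mathbb R^n$ of dimension at most $m$ embeds in $\mu^n_m$;
* for the single space $X=\nu^n_{n-2}$, by Nagórko [N2].

The first question was open even for $X=\nu^n_m$ in general; Engelking posed this case in 1978 [En].

**Theorem A.** Let $X\subset\mathbb R^n$ be any bounded set with $\dim X\le m\le n$, where $m\ne n-2$. For every $\varepsilon>0$ there is an embedding $h:X\to\mathbb R^n$ such that $|h(x)-x|<\varepsilon$ for all $x\in X$ and $\overline{h(X)}\subset\nu^n_m$.

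**Corollary B.** Let $X\subset\mathbb R^n$ be any set of dimension $m$.

1. If $m\neq n-2$, then $X$ has an $m$-dimensional compactification in $\mathbb R^n$, and $X$ embeds in both $\nu^n_m$ and $\mu^n_m$.
2. In all cases, $X$ has an $m$-dimensional compactification in $\mathbb R^{n+1}$.
3. For all $m\le n$, the space $\nu^n_m$ embeds in $\mu^n_m$.

For (1), embed $\mathbb R^n$ in a ball and combine Theorem A, the equality $\dim\nu^n_m=m$, and [S]. If $m=n-2$, then (2) follows from (1) applied in $\mathbb R^{n+1}$, and (3) follows from [N2] and [S]. Part (3) answers Engelking's question completely. **The Problem remains open for $m=n-2\ge2$.**

**Method.** We re-embed $X$ so that it misses a given polyhedron of dimension $n-m-1$. For compact $X$, arcs present no difficulty. For arbitrary $X$ they are the main difficulty, because the dimension hypothesis supplies continua in the complement of $X$, but not paths.

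We therefore use *broken embeddings*, which are undefined on a 2-dimensional set and have small oscillation there. Section 5 constructs broken embeddings that miss a given graph. Section 6 reduces missing a $j$-dimensional polyhedron to missing one of dimension $j-1$. Together they allow the next broken embedding to miss the breaks of the previous one, and the limit is a true embedding.

Repairing each stage by the next is an idea of Štan'ko (see [DV]). We also use spun Bing doubles [B, Li, Ed], van Kampen's finger moves, and, in Section 8, the push-away move of [N2].

## 2. Preliminaries

The letters $M,V$ denote open subsets of $\mathbb R^n$. Triangulations are rectilinear and locally finite. A *polyhedron in $M$* is a subpolyhedron that is closed in $M$. The interior of a simplex $s$ is $s^\circ$.

All metrics induce the usual topology. For every open cover there is a metric in which each set of diameter at most 1 lies in a member of the cover. We therefore express smallness using arbitrary metrics and the constant 1.

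Explicit radial or rotational homeomorphisms are tacitly replaced by close PL secant approximations, preserving the same coordinate half-planes.

A subset of $M$ is **thin** if it is closed in $M$ and lies in a countable union of affine 2-planes. We use these standard PL facts [RS, DV].

**(P1) General position.** In particular, if $n\ge5$, removing a thin set from an open set changes neither its connectedness nor its fundamental group. A thin set misses the $(n-3)$-skeleton of a triangulation with generic vertices.

**(P2) Unknotting.** Let $n\ge2j+2$. Suppose two closed PL embeddings of a $j$-dimensional polyhedron in $M$ are joined by a compactly supported homotopy. Then they are joined by an ambient PL isotopy with compact support in any given neighbourhood of the image of the moving part of the homotopy.

**(P3) Squeezing.** Let $L$ be the $d$-skeleton of a triangulation of $M$, and let $L^*$ be the dual complex, of dimension $n-d-1$. For every open $W\supset L$ there is a PL embedding $M\setminus L^*\to W$ that keeps each point in its simplex.

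**(P4) Blowing up.** For a polyhedron $Z$ in $M$ there are a regular neighbourhood $N$ and a PL homeomorphism $b:M\setminus Z\to M\setminus N$ whose inverse extends continuously over $M$. Both maps can be taken arbitrarily close to the identity, and equal to it outside an arbitrarily small neighbourhood of $Z$.

### Broken embeddings

A **broken embedding** $\varphi:V\dashrightarrow M$ consists of a thin *break set* $A\subset V$ and an injective PL map $\varphi:V\setminus A\to M$. We require each $x\in V$ to have a neighbourhood $O$ with $\varphi(O\setminus A)$ relatively compact in $M$. By invariance of domain, $\varphi$ is an open embedding of $V\setminus A$.

The *cluster set* at $x\in V$ is
$$\varphi[x]=\bigcap_{O\ni x}\overline{\varphi(O\setminus A)},$$
where $O$ runs over the open neighbourhoods of $x$. It is nonempty and compact, and depends upper semicontinuously on $x$. It equals $\{\varphi(x)\}$ if $x\notin A$, and it misses the image of $\varphi$ if $x\in A$.

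For metrics $\rho$ and $d$, we call $\varphi$ **$\rho$-close** if $\rho(x,\varphi(x))\le1$ on $V\setminus A$. We call it **$d$-fine** if $\operatorname{diam}_d\varphi[x]<1$ for all $x\in V$.

If $\psi:V'\dashrightarrow V$ has break set $A'$, then $\varphi\psi$ is a broken embedding with break set $A'\cup\psi^{-1}(A)$. We shall use the following observation.

**(F)** If $\varphi$ is $d$-fine, there is a metric $d'$ on $V$ such that $\varphi\psi$ is $d$-fine whenever $\psi$ is $d'$-fine.

To see this, choose $d'$ so that every set of diameter at most 1 lies in an open set $O$ with $\operatorname{diam}_d\varphi(O\setminus A)<1$.

## 3. Two consequences of the dimension hypothesis

**Lemma 3.1.** Let $\mathcal T$ triangulate $M$, let $P$ be a polyhedron in $M$, let $X\subset M$, and let $q\ge1$. Suppose every simplex $s$ that meets $P$ satisfies
$$\dim(X\cap s^\circ)\le q,\qquad \dim(P\cap s)\le\dim s-q-1 .$$
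Then there are an open $V$ with $X\subset V\subset M$ and a map $f:V\to M\setminus P$ such that $f(V\cap s)\subset s$ for every $s\in\mathcal T$.

*Proof.* First define a map $f_0$ on $X$ by induction over skeleta. On simplices missing $P$, use the identity. For any other simplex $s$, the manifold $s\setminus P$ is $(q-1)$-connected by general position. The Kuratowski–Dugundji extension theorem therefore extends $X\cap\partial s\to s\setminus P$ over $X\cap s$.

For $x\in X$ choose $r_x>0$ with two properties. The ball $B(x,r_x)$ lies in the open star of the carrier of $x$. The set $f_0(X\cap B(x,2r_x))$ lies in a Euclidean ball missing $P$.

Put $V=\bigcup_x B(x,r_x)$, take a subordinate locally finite partition of unity $(\lambda_x)$, and set $f=\sum\lambda_xf_0(x)$. The first property puts $f(y)$ in the carrier of $y$. The second, applied to the $x$ with largest $r_x$ among those with $\lambda_x(y)>0$, gives $f(y)\notin P$. ∎

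Write $G^{(r)}$ for the $r$-th derived subgroup of a group $G$.

**Lemma 3.2.** Let $Q\subset\mathbb R^n$ be an open box and let $X\subset Q$ have $\dim X\le n-3$. Let $C\subset Q\setminus X$ be compact and let $r\ge1$. There is a compact $C'$, with $C\subset C'\subset Q\setminus X$, such that every open $N\supset C'$ contains an open $N'\supset C$ for which $\pi_1(N',x)$ maps into $\pi_1(N,x)^{(r)}$ for all $x\in N'$.

*Proof.* By iteration it suffices to treat $r=1$. Choose a closed box $B\subset Q$ with $C\subset\operatorname{int}B$. Put $E=\mathbb R^n\setminus\operatorname{int}B$ and $M=\mathbb R^n\setminus C$. Triangulate $M$ with $E$ as a subcomplex, and let $P$ be the complex dual to $E\cup M^{(n-3)}$. Then $M\setminus P\simeq E\cup M^{(n-3)}$, so $H_{n-2}(M\setminus P;G)=0$ for every abelian group $G$.

Apply Lemma 3.1 to $X\cup E$ with $q=n-3$. The inclusion $V\to M$ is homotopic to $f$, so it is zero on $H_{n-2}(\,\cdot\,;G)$. Put $C'=\mathbb R^n\setminus V$. By Alexander duality, the restriction $\check H^1(C';G)\to\check H^1(C;G)$ is zero.

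Given $N\supset C'$, take $G=H_1(N)$. The tautological class in $H^1(N;G)$ vanishes on $C$, and hence on some neighbourhood $N'$ of $C$. Thus $H_1(N')\to H_1(N)$ is zero. ∎

## 4. Links with small components

This section gives the form we need of the shrinking of spun Bing doubles. That result is due to Bing [B], Lininger [Li] and Edwards [Ed]; see also [K]. We include a direct proof.

Let $\Theta$ be the closure of the PL homeomorphisms in the homeomorphism group of $S^q$. By piecewise smooth approximation, $\Theta$ contains the rotations, the reparametrizations of latitude, and the suspensions of members of the corresponding group for $S^{q-1}$.

Define the folds $f_\pm:S^q\to S^q$ by $f_\pm(t,w)=(\pm|t|,w)$, where $t\in\mathbb R$ and $w\in\mathbb R^q$. A **tree** of depth $r$ is a family of $2^r$ maps $S^q\to S^q$, defined recursively. The tree of depth 0 is $\{\mathrm{id}\}$. To increase the depth by one, choose $\theta_p\in\Theta$ for each member $p$, and replace $p$ by the two maps $p\theta_pf_\pm$.

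**Lemma 4.1.** For every $\delta>0$ there is a tree all of whose members have image of diameter less than $\delta$.

*Proof.* We use induct on $q$. For $q=0$ both folds are constant.

Let $q\ge1$ and fix real numbers $a<b$. Call $g:S^q\to\mathbb R$ *good* if there is a tree such that each $gp$ has image in $(-\infty,b)$ or in $(a,\infty)$. Good maps form an open set. If $gp$ is good for every member $p$ of some tree, then $g$ is good: graft the trees together, noting that deepening a tree only shrinks images.

Let $\vartheta:S^q\to[0,\pi]$ be the distance from the pole $(0,\dots,0,1)$.

*Claim.* Fix $x\in S^q$. If $g\gamma\vartheta$ is good for every great semicircle $\gamma:[0,\pi]\to S^q$ from $x$ to $-x$, then $g$ is good.

To prove the Claim, suspend a tree on $S^{q-1}$ with very small images, and compose with a rotation taking the pole to $x$. Every resulting member is uniformly close to some $\gamma\vartheta$. The maps $g\gamma\vartheta$ form a compact subset of the open set of good maps, so the Claim follows.

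By the Claim, every $g$ is good once we show that $c\vartheta$ is good for every path $c:[0,\pi]\to\mathbb R$. Cut $[0,\pi]$ into $k+1$ consecutive closed intervals, each mapped by $c$ into $(-\infty,b)$ or into $(a,\infty)$. We induct on $k$, the case $k=0$ being trivial.

Reparametrize so that the first and last cut points are $t_0$ and $\pi-t_0$, and choose $x$ with $\vartheta(x)=t_0$. Along a semicircle $\gamma$ from $x$ to $-x$, the function $\vartheta\gamma$ runs from $t_0$ to $\pi-t_0$ and changes direction at most once. It therefore runs in order through the first $k$ intervals or through the last $k$ intervals. So the path $c\vartheta\gamma$ needs only $k$ intervals, and $(c\vartheta\gamma)\vartheta$ is good by induction. The Claim now shows that $c\vartheta$ is good.

Finally, apply this successively to each coordinate function and each pair $a<b$ of consecutive points in a fine finite grid, grafting trees at each step. ∎

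Write $\mathbb R^n=\mathbb R\times\mathbb R^{n-1}$ with coordinates $(z,v)$. Let $\alpha$ be the $z$-axis, and let $u(z,v)=v/|v|$ for points off $\alpha$. Put $I=[-1,1]^{n-1}$ and identify $\partial I$ radially with $S^{n-2}$.

Define words by $w_0=x_1$ and
$$w_{r+1}=[\,w_r(x_1,\dots,x_{2^r}),\ w_r(x_{2^r+1},\dots,x_{2^{r+1}})\,].$$
In any group $G$, every element of $G^{(r)}$ is a product of values of $w_r$.

**Lemma 4.2.** For every $\delta>0$ there is $r\ge1$ with the following property. Every ball centred on $\alpha$ contains disjoint, co-oriented, flat PL $(n-1)$-discs $\Delta_1,\dots,\Delta_{2^r}$ such that:

* $\alpha$ crosses their interiors transversally and misses their boundaries;
* the signed crossings spell the word $w_r$;
* $\operatorname{diam}u(\partial\Delta_l)<\delta$ for every $l$.

*Proof.* **The model pair.** Write $v=(t,w)\in\mathbb R\times\mathbb R^{n-2}$ and fix a large $R$. Let $\tau$ be the twist of the $(z,t)$-plane whose inverse rotates the circle of radius $\varrho\in[1,2]$ by the angle $2\pi(2-\varrho)$, and which is the identity elsewhere. Choose an isotopy $\tau_s$ supported in the disc of radius 2, with $\tau_s=\tau$ for $s\le R$ and $\tau_s=\mathrm{id}$ for $s\ge R+1$. Let $\Delta_\pm$ be the image of
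$$\{z=0,\ \ 1\le\pm t\le2,\ \ \|w\|_\infty\le R+2\}$$
under the map $(z,t,w)\mapsto(\tau_{\|w\|_\infty}(z,t),w)$.

Co-orient these discs by $z$ before twisting. Following $\tau^{-1}(\alpha)$ into the annulus and out again shows that the crossing word of $\alpha$ is $x_-x_+^{-1}x_-^{-1}x_+$. After reversing one co-orientation, it is $[x_-,x_+]$. The same holds for all parallel lines in a thin tube about $\alpha$.

The sphere $\partial\Delta_\pm$ consists of two flat faces $\{z=0,\ \pm t\in\{1,2\},\ \|w\|_\infty\le R\}$ and an annulus on which $|t|\le2$ and $\|w\|_\infty\ge R$. The map $u$ takes each face homeomorphically onto nearly all of the hemisphere $\pm t>0$. On the annulus, $u$ is close to $(0,w/|w|)$. So for large $R$ we can parametrize $\partial\Delta_\pm$ by $S^{n-2}$ so that $u$ is as close to $f_\pm$ as we wish.

**Iteration.** Take a tree from Lemma 4.1, with all the $\theta_p$ PL. Start with a small disc $\{0\}\times\varepsilon I$.

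Suppose a disc $\Delta$ has been constructed, with $u|_{\partial\Delta}$ close to a member $p$ of the tree. Reparametrize $\Delta$ by the cone on $\theta_p$. Choose a product neighbourhood in which $\Delta=\{0\}\times I$ and the strands of $\alpha$ are vertical.

Insert the model pair in this neighbourhood by compressing $z$ and rescaling $v$ radially. Choose the rescaling so that the thin tube expands to contain all the strands, while $\partial\Delta_\pm$ lands very near $\{0\}\times\partial I$. On the two new boundaries, $u$ is close to $p\theta_pf_\pm$. The letter of $\Delta$ is replaced by a commutator of two new letters.

Repeat this through the tree, with sufficiently small errors. ∎

## 5. Missing a graph

In this section $n\ge6$. Let $Q=(-2,2)\times(-1,1)^{n-1}$, and let $\alpha$ now denote its axis. Fix $\delta>0$, and take $r$ from Lemma 4.2.

Call a compact set $S\subset Q\setminus\alpha$ **$\delta$-small** if both $S$ and $u(S)$ have diameter less than $\delta$. A **line** is a PL embedding $(-2,2)\to Q$ that agrees with $\alpha$ outside a compact interval. Homotopies of lines have compact support. For two lines in a connected open set $O$, write $\beta\equiv\beta'$ in $O$ if the loop $\beta'\beta^{-1}$ lies in $\pi_1(O)^{(r)}$.

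The next lemma is the basic move. Its conclusion (d) is what allows it to be repeated with shrinking supports.

**Lemma 5.1.** Let $O\subset U\subset Q$ be open. Suppose $O$ is connected, $\pi_1(O)$ is finitely generated, and every loop in $O$ is null-homotopic in $U$. Suppose $O$ contains $\alpha$ and a line $\beta$ with $\alpha\equiv\beta$ in $O$. Let $\Omega\subset O$ be nonempty and open, and let $\eta>0$.

Then there is a broken embedding $\chi:Q\dashrightarrow Q$, with compact break set $A\subset U\setminus\beta$, such that:

* (a) $\chi$ is the identity outside a compact subset of $U$, and $\chi(\beta)=\alpha$;
* (b) $|\chi(y)-y|\le\eta$ outside a compact subset of $O$;
* (c) $\chi[y]$ is $\delta$-small for every $y\in A\setminus\Omega$;
* (d) every loop in $\chi(O\setminus A)$ is null-homotopic in $Q\setminus\overline{\chi(Q\setminus(O\cup A))}$.

*Proof.* **Step 1: discs.** Write $\beta\alpha^{-1}$ as a product of values of $w_r$. By adding trivial factors $w_r(g,1,\dots,1)$, we may assume that the arguments that occur generate $\pi_1(O)$.

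For the factors, choose disjoint balls in $O$ of diameter less than $\delta$, centred on $\alpha$ and ordered along it. Apply Lemma 4.2 in each ball. We obtain finitely many discs $\Delta_l$, each labelled by the corresponding argument $g_l\in\pi_1(O)$.

Inside these balls, choose disjoint closed product neighbourhoods $T_l=[-2,2]\times2I$ with $\Delta_l=\{0\}\times I$. In the coordinates of $T_l$, put
$$B_l=[-1,1]\times I,\quad S_l=[-1,1]\times\partial I,\quad a_l=[-1,1]\times\{0\},\quad \Pi_l=[-2,2]\times[0,2e_1].$$
We arrange that each $S_l$ is $\delta$-small. We also arrange that $\alpha\cap T_l$ consists of vertical segments through $\operatorname{int}\Delta_l$ that miss $\Pi_l$.

**Step 2: caps.** Choose disjoint PL arcs $\gamma_l\subset O\setminus\alpha$ as follows. The arc $\gamma_l$ runs along the axis of $T_l$ from $(-1,0)$ to $(-2,0)$, then outside all the $T$'s to $(2,0)$, and then along the axis to $(1,0)$. Closed up by $a_l$, it represents $g_l$. Base paths run through the relevant ball and along $\alpha$.

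The outer part of $\gamma_l$, together with the three sides of $\Pi_l$ on $\partial T_l$, forms a loop in $O$. This loop is null-homotopic in $U$, and hence in $U\setminus\bigcup\operatorname{int}T_l$. General position gives disjoint PL 2-discs $D_l\subset U\setminus\alpha$ such that $\partial D_l=a_l\cup\gamma_l$ and $D_l$ meets the union of the $T$'s exactly in $\Pi_l$.

Write $B,D,a,\gamma$ for the unions over $l$, and put $Z=B\cup D$. The inclusion $O\setminus Z\to O$ induces an isomorphism on $\pi_1$. Choose a line $\beta'\subset O\setminus Z$ that is homotopic to $\beta$ in $O$.

**Step 3: two preliminary maps.** There is a PL homeomorphism $\xi$, compactly supported in $O$, with
$$\xi(\beta)=\beta',\qquad \gamma\subset\xi(\Omega).$$
To obtain it, first use (P2). Then engulf the disjoint arcs $\gamma_l$ in the image of $\Omega$, working in the connected manifold $O\setminus\beta'$.

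Let $c:Q\setminus a\to Q\setminus B$ be a homeomorphism that is the identity outside the $T_l$ and radial in each level of $T_l$. In the levels $|z|\le1$ it maps $2I\setminus\{0\}$ onto $2I\setminus I$. In the other levels it is a homeomorphism of $2I$ fixing $0$. Then $c(Q\setminus D)=Q\setminus Z$.

The set $D'=D\setminus\xi(\Omega)$ is compact and misses $\gamma$. For $y\in D'$, the cluster set $c[y]$ is either a subset of some $S_l$ or a single point of $D\setminus(B\cup\gamma)$. The union $Z'=\bigcup_{y\in D'}c[y]$ is therefore a compact set missing $\alpha\cup a\cup\gamma$.

**Step 4: a homotopy.** We construct a homotopy from $\alpha$ to $\beta'$ whose moving part lies in $Y\cup D$, for some compact $Y\subset O\setminus Z'$.

First slide each strand $[-2,2]\times\{v\}$ of $\alpha\cap T_l$ across the rectangle $[-2,2]\times[0,v]$, keeping its endpoints fixed, so that it runs along the axis of $T_l$. This rectangle misses $Z'$. Next push each passage along $a_l$ across $D_l$ onto $\gamma_l$, and cancel the backtracking along $\gamma_l$.

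The result is a path $\alpha'$ in $O\setminus(B\cup Z')$. Each letter $x_l^{\pm1}$ of the crossing word has become a detour representing $g_l^{\pm1}$. By Step 1, $\alpha'$ is homotopic to $\beta'$ in $O$. Since $B$ is a disjoint union of PL balls, this homotopy can be chosen in $O\setminus B$. By (P1) it can also avoid $Z'\setminus B\subset D$.

**Step 5: blowing up.** Choose generating loops $\lambda_l$ for $\pi_1(O\setminus Z)$, with $\lambda_l$ freely homotopic in $O$ to $\partial D_l$. Choose an open set $O'$, relatively compact in $O$, that contains these homotopies, the set $Y$, the $T_l$, and the support of $\xi$.

Let $b:Q\setminus Z\to Q\setminus N$ be a blow-up that moves points less than $\eta'\le\eta$ and is the identity outside the $\eta'$-neighbourhood of $Z$. Take $\eta'$ so small that:

* $b$ fixes $\beta'$ and the $\lambda_l$;
* the closed $\eta'$-neighbourhoods of $Z$ and $O'$ lie in $U$ and $O$ respectively;
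* $(bc)[y]$ is $\delta$-small for all $y\in D'$;
* the compact set $\Sigma=\bigcup_{y\in Z'}b[y]$ misses $Y$.

We have $\Sigma\subset\partial N$ and $D\subset\operatorname{int}N$. Hence the moving part of the homotopy of Step 4 lies in the open set
$$H=(O'\cup\operatorname{int}N)\setminus\Sigma .$$
By (P2) there is a PL homeomorphism $\zeta$, compactly supported in $H$, with $\zeta(\beta')=\alpha$. Define
$$\chi=\zeta\, b\, c\,\xi,\qquad A=\xi^{-1}(D).$$

Property (a) is immediate. Outside the closed $\eta'$-neighbourhood of $O'$ we have $\chi=b$, which gives (b). Since $\zeta$ is the identity near $\Sigma$, property (c) holds.

The closure that appears in (d) is $F=\overline{b(Q\setminus(O\cup Z))}$. It misses $O'\cup\operatorname{int}N$, and it misses the open set $b(O\setminus Z)$. The fundamental group of the latter set is generated by the loops $b(\lambda_l)=\lambda_l$. Each $\lambda_l$ is freely homotopic in $O'$ to $\partial D_l$, which contracts in $\operatorname{int}N$. So all loops in $b(O\setminus Z)$ contract in $Q\setminus F$. Applying $\zeta$, which fixes $F$, gives (d). ∎

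**Lemma 5.2.** Let $X\subset Q\cap\{|z|\le1\}$ have $\dim X\le n-3$. There are an open $V$ with $X\subset V\subset Q$ and a broken embedding $\varphi:V\dashrightarrow Q\setminus\alpha$ all of whose cluster sets are $\delta$-small. For some $\lambda<1$, the set $V$ contains $Q\cap\{\|v\|_\infty>\lambda\}$, and $\varphi$ is the identity there.

*Proof.* Put $p_\pm=(\pm\frac32,0)$ and $R=\alpha\cap\{|z|\ge\frac32\}$. Let $\Omega$ be the open ball of radius $\frac14$ about $p_+$.

Mazurkiewicz's theorem [En, §1.8] says that if a set of dimension at most $n-2$ is removed from a connected open subset of $\mathbb R^n$, then any two remaining points lie in a continuum in the remainder. So there is a continuum $C\subset Q\setminus X$ containing $p_-$ and $\overline\Omega$. Take $C'$ from Lemma 3.2.

In the closed box $\overline Q$, choose nested compact polyhedral neighbourhoods $G_1\supset G_2\supset\cdots$ of $C'\cup\overline R$. Choose them to have intersection $C'\cup\overline R$ and to miss $\{\|v\|_\infty=1\}$. Let $N_j$ be the component of $Q\cap\operatorname{int}G_j$ containing $C\cup R$. Its fundamental group is finitely generated. Put $N_{-1}=N_0=Q$ and $K_j=Q\setminus N_j$. The interiors of the $K_j$ cover $X$.

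By Lemma 3.2 there are nested connected open neighbourhoods $N'_j\subset N_j$ of $C$ whose loops lie in $\pi_1(N_j)^{(r)}$. For $j\ge1$, form a line $\alpha_j$ from $R$ and an arc in $N_j'$ joining $p_-$ to $p_+$. Put $\alpha_0=\alpha$. Then $\alpha_j\equiv\alpha_{j+1}$ in $N_j$ for every $j\ge0$. These relations survive small perturbations of the lines.

We construct broken embeddings $\varphi_j:Q\dashrightarrow Q$ with compact break sets $A_j$, each equal to the identity outside a compact set, such that:

1. $\alpha_j$ misses $A_j$, and $\varphi_j(\alpha_j)=\alpha$;
2. $\varphi_j[x]$ is $\delta$-small for every $x\in A_j\setminus\Omega$;
3. every loop in $\varphi_j(N_{j-1}\setminus A_j)$ contracts in $U_j=Q\setminus\overline{\varphi_j(K_{j-1}\setminus A_j)}$.

Start with $\varphi_0=\mathrm{id}$. Given $\varphi_j$, perturb $\alpha_{j+1}$ off $A_j$. By compactness of $A_j\setminus\Omega$ and upper semicontinuity, there is $\eta>0$ such that the closed $\eta$-neighbourhoods of the sets in (2) are still $\delta$-small. By (P1), (1) and (3), Lemma 5.1 applies with
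$$O=\varphi_j(N_j\setminus A_j),\qquad U=U_j,\qquad\beta=\varphi_j(\alpha_{j+1}),$$
and with $\varphi_j(\Omega\setminus A_j)$ in the role of $\Omega$. Put $\varphi_{j+1}=\chi\varphi_j$.

Conditions (1) and (3) follow from (a) and (d). At new break points, (2) follows from (c). At an old break point $x$, the set $\varphi_j[x]$ misses $O$. By (b), $\varphi_{j+1}[x]$ lies in its closed $\eta$-neighbourhood, so (2) holds there as well.

Since $\chi$ is supported in $U_j$, the maps $\varphi_{j+1}$ and $\varphi_j$ agree on $K_{j-1}$ and have the same break points there. The sequence therefore stabilizes locally on $V=\bigcup\operatorname{int}K_j$. Let $\varphi$ be its limit.

By (1), the image of $\varphi$ misses $\alpha$. Since $V\cap\Omega=\emptyset$, all its cluster sets are $\delta$-small. On $K_1$ it equals $\varphi_2$, which gives the last assertion. ∎

**Proposition 5.3.** Let $n\ge6$ and let $X\subset M$ have $\dim X\le n-3$. Let $\Gamma$ be a polyhedron in $M$ of dimension at most 1. For all metrics $\rho$ on $M$ and $d$ on $M\setminus\Gamma$, there are an open $V$ with $X\subset V\subset M$ and a $\rho$-close, $d$-fine broken embedding $V\dashrightarrow M\setminus\Gamma$.

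*Proof.* Subdivide $\Gamma$ finely. As $X$ has empty interior, a small PL homeomorphism moves $X$ off the vertices. Then blow up the vertices. Precomposition with these embeddings preserves fineness, so we may assume that $X$ misses a neighbourhood of the vertices.

Choose a discrete family of PL copies of $\overline Q$, one along each edge, each of $\rho$-diameter at most $\frac12$ and meeting $\Gamma$ exactly in its axis. Take them long enough to cover $X\cap\Gamma$, and so that $X$ meets each copy only in $\{|z|\le1\}$.

In each box apply Lemma 5.2. Follow it by the radial embedding that takes $\{0<\|v\|_\infty\le\frac12\}$ onto $\{\frac14<\|v\|_\infty\le\frac12\}$ and fixes the rest. The image is relatively compact in $M\setminus\Gamma$. Hence, if $\delta$ is small enough for that box, $\delta$-small sets are sent to sets of $d$-diameter less than 1.

Extend by the identity over the complement of the union of $\Gamma$, the open boxes and their end faces. The last assertion of Lemma 5.2 ensures that the domain is open and that the maps fit together. ∎

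## 6. From a $j$-complex to a $(j-1)$-complex

**Proposition 6.1.** Let $j\ge2$ and $n\ge2j+2$. Let $X\subset M$ have $\dim X\le n-j-1$, and let $P$ be a polyhedron in $M$ of dimension at most $j$. For all metrics $\rho$ on $M$ and $d$ on $M\setminus P$, there are:

* an open $V$ with $X\subset V\subset M$;
* a polyhedron $\Gamma$ in $V$ of dimension at most $j-1$;
* a $\rho$-close, $d$-fine broken embedding $V\setminus\Gamma\dashrightarrow M\setminus P$.

If $j\ge3$, the break set is empty.

*Proof.* **Setup.** Put $q=n-j-1\ge3$. Choose a triangulation $\mathcal T$ of $M$, of $\rho$-mesh at most $\frac12$, in general position with $P$. Then $\dim(P\cap s)\le\dim s-q-1$ for every simplex $s$ that meets $P$. Take $V$ and $f$ from Lemma 3.1.

Triangulate $V$ with $\rho$-mesh at most $\frac12$, in general position with $\mathcal T$. Let $L$ be the $(q+1)$-skeleton and let $\Gamma=L^*$. Note that $L\cap s$ has codimension at least $j$ in each $s\in\mathcal T$. By (P3), it suffices to find a $d$-fine broken embedding of a neighbourhood of $L$ into $M\setminus P$ that keeps each point in its simplex of $\mathcal T$.

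Subdivide $L$ so that each open simplex lies in an open simplex of $\mathcal T$. List its simplices as $\sigma_1,\sigma_2,\dots$, each after its faces. If $j=2$ and $\dim\sigma_i=q+1$, choose a smaller $(q+1)$-simplex $\Delta_i\subset\sigma_i^\circ$, called a *puncture*. Otherwise put $\Delta_i=\emptyset$. Set
$$K_i=\bigcup_{h\le i}(\sigma_h\setminus\Delta_h^\circ).$$

Choose a triangulation of $V$ that refines $\mathcal T$ and has all the $\sigma_i$ and $\Delta_i$ as subcomplexes. For a finite subcomplex $K$, let $\ell_K$ be the function that is linear on the barycentric subdivision, equals 0 on $K$, and equals 1 at all other vertices. We shall choose $\varepsilon_i\in(0,1)$ and put
$$R_0=\emptyset,\qquad R_i=R_{i-1}\cup\{\ell_{K_i}\le\varepsilon_i\}.$$

Suppose $K\supset K_{i-1}$. Pushing away from $K$ along join lines preserves open simplices and does not decrease $\ell_{K_h}$ for any $h<i$. Hence, if $Y$ is an open simplex of $\mathcal T$ or of $L$, the inclusion
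$$Y\setminus(K\cup R_{i-1})\hookrightarrow Y\setminus K\quad\text{is a homotopy equivalence.}\tag{$*$}$$

**Induction.** We construct PL homeomorphisms $\varphi_i$ of $M$ that preserve every simplex of $\mathcal T$, with $\varphi_0=\mathrm{id}$, such that:

1. $\varphi_i=\varphi_{i-1}$ on $R_{i-1}$, and $\varphi_i(R_i)\cap P=\emptyset$;
2. on the union of the $\sigma_h$ with $h\le i$ and $\dim\sigma_h\le q$, the map $\varphi_i$ is homotopic to $f$ in $M\setminus P$, with each point staying in its simplex of $\mathcal T$;
3. $\operatorname{diam}_d\varphi_i(\partial\Delta_h)<1$ for $h\le i$.

Write $\sigma=\sigma_i$, $\Delta=\Delta_i$ and $R=R_{i-1}$, and let $s\in\mathcal T$ be the carrier of $\sigma$. We modify $\varphi_{i-1}$ by precomposing with the ends of compactly supported isotopies of $s^\circ\setminus R$. Such an isotopy extends over $M$, preserving the simplices of $\mathcal T$ and fixing $R$, by tapering it off normally to $s$. Let $P'$ always denote the preimage of $P$ under the current homeomorphism. It misses $R$, and $R\supset\partial\sigma$.

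*Case 1: $\dim\sigma\le q$.* General position in $s^\circ$ makes $\sigma$ miss $P'$. The obstruction to extending the homotopy (2) over $\sigma$ lies in $\pi_{\dim\sigma}(s\setminus P)$, so it vanishes if $\dim\sigma<q$.

Suppose $\dim\sigma=q$. The group $\pi_q(s\setminus P')=H_q(s\setminus P')$ is generated by small meridian spheres of $P'\cap s^\circ$. By $(*)$ and general position, $s^\circ\setminus(R\cup\sigma\cup P')$ is connected. We can therefore push a finger of $\sigma$ along an arc and around any such meridian, with either sign, by an isotopy supported in $s^\circ\setminus R$. Finitely many finger moves remove the obstruction.

*Case 2: $\dim\sigma=q+1$.* Here $\dim s=n$. If $j=2$, first use an isotopy of the connected manifold $s^\circ\setminus R$ to put the image of $\Delta$ in a subset of $M\setminus P$ of $d$-diameter less than 1. For all $j$, put
$$H=s^\circ\setminus(R\cup\partial\Delta),\qquad H'=s^\circ\setminus(R\cup K_i).$$

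The set $H'$ is simply connected. By $(*)$ it is enough to check this for $s^\circ\setminus K_i$. For $j\ge3$ it follows from general position. For $j=2$, the fundamental group is normally generated by the meridians of the punctured $(n-2)$-simplices. Each meridian slides to the corresponding puncture and contracts through it.

By $(*)$, the difference $H\setminus H'=\sigma^\circ\setminus(R\cup\Delta)$ is connected. It is a flat submanifold of codimension $j$ that is closed in $H$. So $(H,H')$ is $(j-1)$-connected, and the Thom isomorphism and the relative Hurewicz theorem give $\pi_j(H,H')=\mathbb Z$.

There is thus a single obstruction to deforming $P'\cap s^\circ$ into $H'$ within $H$ with compact support. It is the class of the intersection cocycle with $\sigma$ in
$$H^j_c(P'\cap s^\circ;\mathbb Z)\cong H_q(s\setminus P').$$
Under this duality it corresponds to $[\partial\sigma]$. That class is zero by (2), because $f$ maps all of $\sigma$ into $s\setminus P$.

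So the deformation exists. Make its end an embedding by general position, and apply (P2) in $H$. After the corresponding modification, $P'$ misses $K_i$, and the image of $\partial\Delta$ is unchanged.

In both cases, choose $\varepsilon_i$ so small that $R_i$ misses $P'$. This completes the induction.

**The limit.** The $\varphi_i$ stabilize to a PL embedding $\varphi:W\to M\setminus P$, where $W=\bigcup\operatorname{int}R_i$. For $j\ge3$, the set $W$ is a neighbourhood of $L$ and we are done.

Let $j=2$. Choose slightly larger simplices $\Delta_i^+\subset\sigma_i^\circ$ and small normal squares $J_i$. Arrange that the boxes $\Delta_i^+\times J_i$ form a discrete family in $V$, that each lies in an open simplex of $\mathcal T$, and that each meets $L$ only in $\Delta_i^+$. By (3), we can also arrange that $(\Delta_i^+\setminus\Delta_i^\circ)\times J_i$ lies in $W$ and has image of $d$-diameter less than 1.

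Remove the boxes from $W$ and add the sets $\Delta_i^+\times\operatorname{int}J_i$. The result is an open neighbourhood of $L$. On each added set, precompose $\varphi$ with the radial homeomorphism $\Delta_i^+\setminus\{o_i\}\to\Delta_i^+\setminus\Delta_i$ in the first factor, where $o_i$ is the centre. This gives a $d$-fine broken embedding with break set $\bigcup_i\{o_i\}\times\operatorname{int}J_i$. ∎

## 7. Removing the breaks

**Lemma 7.1.** Proposition 5.3 remains true when $\Gamma$ is replaced by any thin set $A\subset M$.

*Proof.* By (P1) and (P3), there are a 2-dimensional polyhedron $P$ and a $3\rho$-close PL embedding $M\setminus P\to M\setminus A$. Pull $d$ back by this embedding. Apply Proposition 6.1 with $j=2$, and then Proposition 5.3, both with the metric $3\rho$. We obtain
$$V\dashrightarrow V_1\setminus\Gamma\dashrightarrow M\setminus P\longrightarrow M\setminus A .$$
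The composite is $\rho$-close. By (F), the leftmost map can be chosen so that the composite is $d$-fine. ∎

**Theorem 7.2.** Let $j=0$, or let $j\ge2$ and $n\ge2j+2$. Let $X\subset M$ have $\dim X\le n-j-1$, and let $P$ be a polyhedron in $M$ of dimension at most $j$. For every metric $\rho$ on $M$ there is an embedding $h:X\to M\setminus P$ with $\rho(h(x),x)\le1$ for all $x\in X$.

*Proof.* The case $j=0$ holds because $X$ has empty interior.

Let $j=2$. Put $V_0=M$ and $A_0=P$, and let $\Phi_0$ be the inclusion of $M\setminus P$ in $M$. Using Lemma 7.1, choose successively broken embeddings
$$\varphi_i:V_i\dashrightarrow V_{i-1}\setminus A_{i-1},\qquad X\subset V_i\subset V_{i-1},$$
with break sets $A_i$. Put $\Phi_i=\Phi_{i-1}\varphi_i$ and $M_i=\Phi_i(V_i\setminus A_i)$. The sets $M_i$ are open and decreasing.

Once $\Phi_i$ is chosen, choose a complete metric $d_i$ on $M_i$ such that
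$$d_0\ge\rho,\qquad d_i\ge d_{i-1},\qquad d_i(y,y')\ge|\Phi_i^{-1}(y)-\Phi_i^{-1}(y')|.$$
When choosing $\varphi_i$, we require the following for all $x\in V_i$:

1. $\operatorname{diam}_{d_{i-1}}\Phi_i[x]<2^{-i}$;
2. $|y-x|\le2^{-i}$ for all $y\in\varphi_i[x]$, and also $\rho(x,y)\le1$ if $i=1$;
3. if $i\ge2$, then $\operatorname{diam}_{d_{i-2}}(\Phi_{i-1}[x]\cup\Phi_i[x])<2^{-i+1}$.

Condition (1) is a fineness condition, and (2) is a closeness condition. So is (3). Indeed, by (1) for $\Phi_{i-1}$, the set $V_{i-1}$ is covered by open sets $O$ for which $\Phi_{i-1}(O\setminus A_{i-1})$ has $d_{i-2}$-diameter less than $2^{-i+1}$. It suffices that $\{x\}\cup\varphi_i[x]$ lie in one of them.

Let $x\in X$. By (1), (3) and completeness, the sets $\Phi_l[x]$ converge in every $M_i$ to a single point $h(x)$. Moreover,
$$d_i(h(x),y)\le2^{-i}\quad\text{for all }y\in\Phi_{i+1}[x].$$
This estimate, together with (1) and upper semicontinuity, shows that $h$ is continuous. It also gives
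$$|\Phi_i^{-1}h(x)-x|\le2^{-i}+2^{-i-1}.$$
So $h$ is injective, and $h^{-1}$ is the uniform limit of the continuous maps $\Phi_i^{-1}|_{h(X)}$. Thus $h$ is an embedding into $M_0=M\setminus P$, with $\rho(h(x),x)\le2$. Rescaling $\rho$ finishes the case $j=2$.

For $j\ge3$ we use induction on $j$. Proposition 6.1, applied with $2\rho$, gives an unbroken embedding $V\setminus\Gamma\to M\setminus P$. The case $j-1$, applied with $2\rho$, gives an embedding $X\to V\setminus\Gamma$. Their composite is the required map. ∎

## 8. Proof of Theorem A

The case $m=n$ is trivial. The case $n\ge2m+1$ is the classical embedding theorem in its approximation form [HW, Ch. V]. In the remaining cases put $j=n-m-1$. Then either $j=0$, or $j\ge2$ and $n\ge2j+2$, so Theorem 7.2 applies.

Choose a closed cube $T$ containing the $\varepsilon$-neighbourhood of $X$. Write $T\setminus\nu^n_m=P_1\cup P_2\cup\cdots$, where each $P_i$ is the intersection of $T$ with a $j$-plane.

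We construct embeddings $h_i:X\to\mathbb R^n$, open sets $M_i\supset h_i(X)$, complete metrics $d_i$ on $M_i$, and continuous maps $g_i:M_i\to\mathbb R^n$ such that
$$|g_ih_i(x)-x|\le2^{-i},\qquad d_i(y,y')\ge|g_i(y)-g_i(y')|.$$
Start with the inclusion $h_0$, the set $M_0=\mathbb R^n$, the map $g_0=\mathrm{id}$, and the Euclidean metric.

At step $i$, choose a small $\varepsilon_i>0$. Theorem 7.2, applied to $h_{i-1}(X)\subset M_{i-1}$, gives an embedding $h_i':X\to M_{i-1}\setminus P_i$ with
$$d_{i-1}(h_i',h_{i-1})\le2^{-i},\qquad|h_i'-h_{i-1}|\le\varepsilon_i .$$
Let $b_i$ be a blow-up of $P_i$ in $\mathbb R^n$, and let $c_i:\mathbb R^n\to\mathbb R^n$ extend $b_i^{-1}$, both moving points at most $\varepsilon_i$. Put $h_i=b_ih_i'$. Then $h_i(X)$ has positive distance from $P_i$.

Applying a partition of unity to $h_i^{-1}$ gives $g_i$ on some open set $M_i$ with
$$h_i(X)\subset M_i\subset b_i(M_{i-1}\setminus P_i).$$
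Choose $d_i$ so that, in addition, $d_i(y,y')\ge d_{i-1}(c_iy,c_iy')$.

Each $c_i$ is uniformly continuous. We can therefore let the $\varepsilon_i$ decrease so quickly that:

* $2\sum_i\varepsilon_i<\varepsilon$;
* $2\sum_{l>i}\varepsilon_l<\operatorname{dist}(h_i(X),P_i)$ for each $i$;
* for each $i$, the maps $c_{i+1}\cdots c_l$ converge uniformly, as $l\to\infty$, to a map $\kappa_i$.

The maps $h_i$ then converge uniformly to a map $h$ with $|h(x)-x|<\varepsilon$. The closure of $h(X)$ lies in $T$ and misses every $P_i$, so it lies in $\nu^n_m$.

It remains to show that $h$ is an embedding. Fix $i$ and $x\in X$. For $l\ge i$ put $y_l=c_{i+1}\cdots c_lh_l(x)\in M_i$. Since $c_lh_l=h_l'$, we have $d_i(y_l,y_{l-1})\le2^{-l}$. So $y_l$ converges in $M_i$ to a point within $d_i$-distance $2^{-i}$ of $h_i(x)$. By uniform convergence, this point is $\kappa_ih(x)$.

Thus $g_i\kappa_i$ is defined and continuous on $h(X)$, and
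$$|g_i\kappa_ih(x)-x|\le2^{1-i}\quad\text{for all }x\in X .$$
Hence $h$ is injective, and its inverse is a uniform limit of continuous maps. This proves Theorem A. ∎
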